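\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\let\eps\varepsilon
\def\Prob{\mathbb{P}}
\def\Exp{\mathbb{E}}
\def\TT{\mathbb{T}}
\def\cF{\mathcal{F}}
\def\cK{\mathcal{K}}
\def\cR{\mathcal{R}}
\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\Po}{Po}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{claim}[theorem]{Claim}

\title{The sharp constant in Tur\'an's theorem for random graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Conlon and Gowers, and Schacht, proved that Tur\'an's theorem holds
approximately in $G(n,q)$ when $q\ge Cn^{-2/(r+1)}$. Allen, B\"ottcher,
Hladk\'y and Piguet extended this to the case where only a random set of
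$r$-cliques is forbidden. Both results locate a threshold up to a constant
factor.

We show that, for every $r\ge3$ and every sufficiently large fixed $C$, the
proportion of edges in a largest $K_r$-free subgraph of
$G(n,Cn^{-2/(r+1)})$ converges. The limit is an explicit maximum over two real
variables, and the same formula holds with random restrictions.

It follows that for every sufficiently small $\eps>0$ the threshold for being
$\eps$-Tur\'annical is sharp, and that its constant converges to the root of an
explicit equation.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

Write $\ex(G,K_r)$ for the largest number of edges in a $K_r$-free subgraph of
a graph $G$. This is always at least $\frac{r-2}{r-1}e(G)$, and by Tur\'an's
theorem the bound is asymptotically tight when $G$ is complete. The study of
the same question for random graphs goes back to Frankl and R\"odl~\cite{FR} and
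to Babai, Simonovits and Spencer~\cite{BSS}. The following theorem was
conjectured by Kohayakawa, {\L}uczak and R\"odl~\cite{KLR}. As usual, a.a.s.\
means with probability tending to one.

\begin{theorem}[Schacht~\cite{Sch}, Conlon \& Gowers~\cite{CG}]\label{thm:CGS}
For all $r\ge3$ and $\eps>0$ there is $C$ such that if $q\ge Cn^{-2/(r+1)}$,
then a.a.s.\ $G=G(n,q)$ satisfies $\ex(G,K_r)\le(1+\eps)\frac{r-2}{r-1}e(G)$.
\end{theorem}

For much smaller $q$ almost no edge lies in an $r$-clique. So the ratio
$\ex(G,K_r)/e(G)$ falls from $1$ to $\frac{r-2}{r-1}$ inside the \emph{critical
window} $q=\Theta(n^{-2/(r+1)})$. Theorem~\ref{thm:CGS} does not say what the
ratio is there, nor whether it converges. Equivalently, it does not identify
the best constant $C$.

We answer these questions in the upper part of the window, which is the part
that corresponds to small $\eps$. Throughout, let
\[
 s:=r-1,\qquad k:=\tbinom r2,\qquad h(y):=y(1-\log y),\quad h(0):=0 .
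\]
For a map $\chi\colon[r]\to[s]$ let $i(\chi)$ be the number of pairs on which
$\chi$ is constant. Define
\begin{align}
 \tau_r(a,b)&:=s^{-r}\sum_{\chi\colon[r]\to[s]}a^{i(\chi)}\,b^{\,k-i(\chi)}\,,\notag\\
 f_r(c)&:=\max_{a,b\in[0,1]}
 \Big(\frac1s\,h(a)+\frac{s-1}s\,h(b)-\frac{2c}{r!}\,\tau_r(a,b)\Big)\,.\label{eq:f}
\end{align}
For example, $f_3(c)$ is the maximum of
$\frac12\big(h(a)+h(b)\big)-\frac c{12}(a^3+3ab^2)$.

\begin{theorem}\label{thm:intro}
For every $r\ge3$ there is $c_0$ such that if $q^{k-1}n^{r-2}\to c\in[c_0,\infty)$
and $G=G(n,q)$, then $\ex(G,K_r)/e(G)\to f_r(c)$ in probability.
\end{theorem}

Allen, B\"ottcher, Hladk\'y and Piguet~\cite{ABHP} placed Theorem~\ref{thm:CGS}
in a wider setting, where cliques are forbidden only on prescribed vertex sets.

\begin{definition}[$\eps$-Tur\'annical~\cite{ABHP}]
Let $\cF$ be an $r$-uniform hypergraph on the vertex set of a graph $G$. A
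subgraph $S$ of $G$ is \emph{undetected} if no hyperedge of $\cF$ is a clique of
$S$. Let $\ex(G,\cF)$ be the largest number of edges in an undetected subgraph.
We call $\cF$ \emph{$\eps$-Tur\'annical for $G$} if
$\ex(G,\cF)\le(1+\eps)\frac{r-2}{r-1}e(G)$.
\end{definition}

Let $\cR^{(r)}(n,p)$ be the binomial random $r$-uniform hypergraph, taken
independently of $G(n,q)$. It is shown in~\cite{ABHP} that the threshold for
$\cR^{(r)}(n,p)$ to be $\eps$-Tur\'annical for $G(n,q)$ lies between two
constant multiples of
\[
 \vartheta_q(n):=\big(q^{k-1}n^{r-2}\big)^{-1}.
\]
We prove Theorem~\ref{thm:intro} in this generality, and so determine the
constant for all small $\eps$.

\smallskip\noindent{\bf Organisation.}
Section~\ref{sec:results} contains the full statements, a comparison with
earlier work, and notation. In Section~\ref{sec:cavity} we analyse the equations
behind~\eqref{eq:f}. In Section~\ref{sec:local} we compute how much can be
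gained by local changes to a fixed partition of the vertices.
Section~\ref{sec:exp} provides the expansion properties which exclude any
further gain, and Section~\ref{sec:proof} completes the proofs.
Section~\ref{sec:conc} describes what remains open.

\section{Results}\label{sec:results}

\subsection{The limiting density}

Theorem~\ref{thm:intro} is the case $p=1$ of our main result.

\begin{theorem}\label{thm:main}
For every $r\ge3$ there is $c_0$ with the following property. Let $p=p_n$ and
$q=q_n$ be any sequences of probabilities with
$p/\vartheta_q(n)\to c\in[c_0,\infty)$, and let $G=G(n,q)$ and
$\cR=\cR^{(r)}(n,p)$. Then
\[
 \frac{\ex(G,\cR)}{e(G)}\longrightarrow f_r(c)\qquad\text{in probability.}
\]
\end{theorem}

In particular the limit depends on the two sources of randomness only through
$c$. The next proposition gives the exact rate at which the Tur\'an density is
approached.

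\begin{proposition}\label{prop:f}
The function $f_r$ is continuous and strictly decreasing on $[0,\infty)$. With
$\lambda:=c/(r-1)^{r-2}$ we have, as $c\to\infty$,
\[
 f_r(c)=\frac{r-2}{r-1}+\frac{e^{-\lambda}}{r-1}+O\big(\lambda^2e^{-2\lambda}\big)\,.
\]
\end{proposition}

\subsection{Sharp thresholds}

Since $f_r(0)=1$, for $0<\eps<1/(r-2)$ there is a unique $c_\eps$ with
$f_r(c_\eps)=(1+\eps)\frac{r-2}{r-1}$. By Proposition~\ref{prop:f},
\begin{equation}\label{eq:ceps}
 c_\eps=(r-1)^{r-2}\Big(\log\frac1{(r-2)\eps}+o(1)\Big)\qquad\text{as }\eps\to0\,.
\end{equation}

\begin{corollary}\label{cor:threshold}
For every $r\ge3$ there is $\eps_0>0$ such that for all $0<\eps<\eps_0$ and
$\gamma>0$, and all sequences $p,q$ with $qn^2\to\infty$,
\begin{multline*}
 \lim_{n\to\infty}\Prob\big(\cR^{(r)}(n,p)\text{ is $\eps$-Tur\'annical for }G(n,q)\big)\\
 =\begin{cases}0&\text{if }p\le(1-\gamma)\,c_\eps\vartheta_q(n),\\
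 1&\text{if }p\ge(1+\gamma)\,c_\eps\vartheta_q(n).\end{cases}
\end{multline*}
\end{corollary}

Taking $p=1$, the infimum of the constants $C$ for which Theorem~\ref{thm:CGS}
holds is $c_\eps^{1/(k-1)}$. Taking $q=1$ gives the constant for random
restrictions on the complete graph.

\subsection{Earlier work and method}

Sharp results were known above the critical window. DeMarco and Kahn~\cite{DK}
found the order of $q$ from which every largest $K_r$-free subgraph is exactly
$(r-1)$-partite. The sharp threshold for this property is due to Hoshen and
Samotij~\cite{HS} and Hoshen, Samotij and Zhukovskii~\cite{HSZ}. To first order,
it is what~\eqref{eq:ceps} gives on formally substituting $\eps=1/(qn^2)$.

Inside the window, Kahn and Park~\cite{KP} bounded $\ex(G,K_3)$ from below by
locally improving a random bipartition. Kwan and Pham~\cite{KwP} and Jenssen,
Perkins, Potukuchi and Simkin~\cite{JPPS} recently obtained variational formulae
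for the probability that $G(n,q)$ itself contains no copy of a given graph. That
is a large deviation question, whereas ours concerns a typical $G(n,q)$, and we
do not use their results. To our knowledge, neither the existence nor the value
of the limit in Theorem~\ref{thm:intro} was known for any large~$c$.

Our proof begins as in~\cite{BSS,DK}. A largest undetected subgraph is close to
$s$-partite, and we compare the edges it gains inside the classes with those it
loses between them. In the critical window both quantities are a positive
proportion of all edges, and the gain exceeds the loss, so the difference has to
be computed exactly. We isolate a \emph{core} of edges inside the classes which
it never pays to use. Cores of this kind are familiar from planted satisfiability
and colouring~\cite{AK,FMV}. Deleting the core leaves mostly small trees, which
we solve by the recursion underlying the algorithm of Karp and Sipser~\cite{KS}.
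The main difficulty is to prove enough expansion for the family of cliques, whose
members are dependent and can cluster at vertices.

\subsection{Notation}

Unless stated otherwise, $p$, $q$, $c$, $G$ and $\cR$ are as in
Theorem~\ref{thm:main}. We identify graphs with their edge sets, and put
\[
 \kappa:=c/(r-2)!\,,\qquad\lambda:=c/s^{r-2},\qquad m:=qn\,,\qquad M:=qn^2/2\,.
\]
A \emph{copy} is an $r$-clique of $G$ whose vertex set belongs to $\cR$. Let
$\deg(e)$ be the number of copies containing the edge $e$.

Since $p\le1$ we have $q=\Omega(n^{-2/(r+1)})$. Hence $m=\Omega(n^{1/2})$, and
$\sigma_j:=(nq^{(j+1)/2})^{j-2}\to\infty$ for $3\le j\le r-1$. Therefore
\begin{equation}\label{eq:overlap}
 n^{r-j}p\,q^{k-\binom j2}=\frac{c+o(1)}{\sigma_j}\to0\quad(3\le j\le r-1),
 \qquad\text{and}\qquad pq\to0\,.
\end{equation}
Call a copy \emph{overlapping} if it shares at least three vertices with another
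copy. By~\eqref{eq:overlap},
\begin{equation}\label{eq:second}
 \Exp\,\#\{\text{overlapping copies}\}=o(M)\qquad\text{and}\qquad
 \Exp\sum_{e\in G}\deg(e)^2=O(M)\,.
\end{equation}
By Chernoff's bound, a.a.s.\ all vertex degrees of $G$ are $(1+o(1))m$ and
\begin{equation}\label{eq:mixing}
 \#\{(u,u')\in U\times U'\colon uu'\in G\}=q|U||U'|+o(M)
 \quad\text{for all }U,U'\subseteq[n]\,.
\end{equation}
For Chernoff's, Harris's and Janson's inequalities we refer to~\cite{JLR}.

\section{The cavity equations}\label{sec:cavity}

Fix $\delta_0=\delta_0(r)>0$ so small that every $x\in\mathbb C^s$ with
$\max_l|x_l-1/s|\le2\delta_0$ satisfies
\[
 \Big|s^{s-1}\prod_{l\ne i}x_l-1\Big|\le\tfrac1{10}\qquad\text{for all }i\,.
\]
A probability vector $x$ is \emph{nearly uniform} if
$\max_l|x_l-1/s|\le\delta_0$. For a symmetric $s\times s$ matrix $y$ put
\[
 D_{ij}(x,y):=\kappa\sum_{l_3,\dots,l_r\in[s]}x_{l_3}\cdots x_{l_r}
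 \prod_{\substack{1\le u<v\le r\\(u,v)\ne(1,2)}}y_{l_ul_v}\,,
 \qquad\text{where }l_1=i,\ l_2=j\,.
\]
Let $y^0$ have zeros on the diagonal and ones elsewhere, and let
\begin{equation}\label{eq:rec}
 y^{\ell+1}_{ij}:=\exp\big(-D_{ij}(x,y^\ell)\big)\,.
\end{equation}

\begin{lemma}\label{lem:cavity}
If $c$ is sufficiently large and $x$ is nearly uniform, then $y^\ell$ converges
to a matrix $y(x)$. Writing $D_{ij}=D_{ij}(x,y(x))$, the function
\[
 F(x):=\sum_{i,j}x_ix_j\,e^{-D_{ij}}\Big(1+\big(1-\tfrac1k\big)D_{ij}\Big)
\]
satisfies $F(x)\le f_r(c)$, with equality when $x$ is uniform.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:cavity} and Proposition~\ref{prop:f}]
Here implied constants depend only on $r$. Allow $x$ to be complex, with
$\max_l|x_l-1/s|\le2\delta_0$. Let $P$ be the polydisc of complex symmetric
matrices with $|y_{ii}|<e^{-\lambda/2}$ and $|y_{ij}-1|<e^{-\lambda/4}$ for
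$i\ne j$. Use the weighted maximum norm in which $P$ is the unit ball
around~$y^0$.

If $i\ne j$, every term of $D_{ij}$ contains a diagonal entry of $y$. So does
every term of $D_{ii}$, except those in which $l_3,\dots,l_r$ is an ordering of
$[s]\setminus\{i\}$. Thus on $P$
\[
 D_{ij}=O(\lambda e^{-\lambda/2})\quad(i\ne j),\qquad
 D_{ii}=c\prod_{l\ne i}x_l+O(\lambda e^{-\lambda/4})\,,
\]
and in particular $\operatorname{Re}D_{ii}\ge0.8\lambda$. Hence the map
in~\eqref{eq:rec} sends $P$ into the ball of radius $O(\lambda e^{-\lambda/4})$
around $y^0$. By Cauchy's estimates it is a $\frac12$-contraction of the closed
ball of radius $\frac12$. So it has a unique fixed point $y(x)$ in $P$, and
$y^\ell\to y(x)$ uniformly in $x$.

It follows that $F$ is holomorphic, and that
$F(x)=\sum_{i\ne j}x_ix_j+O(\lambda e^{-\lambda/2})$. By Cauchy's estimates
again, the second derivatives of the error term at nearly uniform vectors tend to
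zero as $c\to\infty$. On probability vectors the main term equals
$1-\sum_ix_i^2$. So $F$ is concave on the nearly uniform vectors. Being
symmetric, it is largest at the uniform one.

Now let $x$ be uniform, and let $y$ have diagonal entries $a$ and off-diagonal
entries $b$. As $2ck/r!=\kappa$, we have
\begin{gather*}
 \tfrac{2c}{r!}\,\partial_a\tau_r=\tfrac1sD_{11}\,,\qquad
 \tfrac{2c}{r!}\,\partial_b\tau_r=\tfrac{s-1}sD_{12}\,,\\
 \tfrac{2c}{r!}\,\tau_r=\tfrac1k\sum_{i,j}x_ix_jy_{ij}D_{ij}\,.
\end{gather*}
Let $(a,b)$ attain the maximum in~\eqref{eq:f}, for some $c>0$. Since
$h'(y)=-\log y$, it lies in $(0,1)^2$, and so $a=e^{-D_{11}}$ and
$b=e^{-D_{12}}$. In particular $\tau_r(a,b)>0$, which shows that $f_r$ is
strictly decreasing. Continuity of $f_r$ is clear.

Comparing with the point $(0,1)$ gives $f_r(c)\ge\frac{s-1}s$, and so
$s^{1-r}a^k\le\tau_r(a,b)=O(1/c)$. Hence $a\to0$ as $c\to\infty$, and then
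$h(b)\to1$, that is, $b\to1$. For large $c$ this gives
$D_{11}\ge\lambda b^{k-1}\ge0.8\lambda$, and $D_{12}=O(\lambda a)$. Thus $y\in P$,
so $y=y(x)$. Substituting $h(y_{ij})=y_{ij}(1+D_{ij})$ into~\eqref{eq:f} yields
$f_r(c)=F(x)$.

Finally, $b=1-O(\lambda a)$ and $D_{11}=\lambda+O(\lambda^2a)$, whence
$a=e^{-\lambda}+O(\lambda^2e^{-2\lambda})$. Moreover
\[
 h(b)=1-O(\lambda^2a^2),\quad h(a)=a+\lambda a+O(\lambda^2a^2),\quad
 \tfrac{2c}{r!}\tau_r=\tfrac{\lambda a}s+O(\lambda^2a^2)\,.
\]
This gives the expansion in Proposition~\ref{prop:f}.
\end{proof}

\section{Local improvements of a fixed partition}\label{sec:local}

By a \emph{system} we mean a graph whose vertices are partitioned into $s$
classes, together with a family of $r$-cliques, called copies, such that each
edge lies in finitely many of them. An edge is \emph{internal} if its ends are in
the same class, and \emph{crossing} otherwise. Every copy has an internal edge.
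It is \emph{special} if it has exactly one.

Components, distances and trees refer to the bipartite incidence graph between
edges and copies. When we delete an edge from a system, we also delete the copies
containing it. For a finite system, $\alpha$ is the largest size of a set of
edges containing no copy. A partition $\Pi$ of $[n]$ into $s$ classes turns $G$
and its copies into a system $\cK$, with $\alpha(\cK)=\ex(G,\cR)$.

\subsection{Trees}

For an edge $e$ of a copy $K$ we define \emph{messages} $g^\ell(e,K)\in\{0,1\}$.
Let $g^0(e,K)=1$ if and only if $e$ is crossing. Say that $K$ \emph{warns} $e$ at
time $\ell$ if $g^\ell(e',K)=1$ for all other edges $e'$ of $K$. Let
$g^{\ell+1}(e,K)=1$ if and only if no copy other than $K$ warns $e$ at time
$\ell$. The \emph{weight} of $e$ at time $\ell$ is $1$ if no copy warns it,
$1-1/k$ if exactly one does, and $0$ otherwise.

\begin{lemma}\label{lem:finite}
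In a finite tree the messages are eventually constant, and $\alpha$ is the sum of
the limiting weights.
\end{lemma}

\begin{proof}
The first statement follows by induction from the leaves. Root the tree at an
edge. Let $T_e$ consist of $e$ and its descendants, and put
$g(e):=\alpha(T_e)-\alpha(T_e-e)\in\{0,1\}$. The system $T_e-e$ is the disjoint
union of the $T_{e'}$ over the other edges $e'$ of the copies directly below $e$.
Hence $\alpha=\sum_eg(e)$. Also, $g(e)=1$ if and only if each of these copies has
an edge $e'\neq e$ with $g(e')=0$. So, by induction, $g(e)=1$ if and only if in
the limit no copy below $e$ warns $e$.

Call a copy \emph{tight} if all $k$ limiting messages into it equal $1$. An edge
is warned exactly once if and only if it lies in a tight copy, and this copy is
then the one that warns it. Thus $g(e)=1$ precisely when $e$ is not warned or the
copy directly above $e$ is tight. Each tight copy is directly above $k-1$ of its
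$k$ edges, and the lemma follows.
\end{proof}

For a probability vector $x$ let $\TT=\TT(x)$ be the following random system.
Start with a root edge. Every edge independently gives birth to $\Po(\kappa)$
copies, each consisting of that edge and $r-2$ new vertices. The $k-1$ new edges
of each copy reproduce in the same way. Every vertex independently joins class
$l$ with probability $x_l$. The next lemma is standard; compare~\cite{KP} for
triangles.

\begin{lemma}\label{lem:limit}
Let $\Pi=\Pi_n$ be deterministic partitions whose class proportions converge to a
nearly uniform vector $x$. Let $\varphi(e)$ depend only on a neighbourhood of $e$
of bounded radius, and satisfy $|\varphi(e)|\le1+\deg(e)$. Then
$\Exp\sum_{e\in G}\varphi(e)=\big(\Exp\varphi(\text{root of }\TT)+o(1)\big)M$.
\end{lemma}

\begin{proof}
By~\eqref{eq:second} it suffices to show that the neighbourhood of a uniformly
random pair, conditioned to be an edge, converges in distribution. Let $T$ be a
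possible outcome of the first $d$ generations of $\TT$. Call its edges of
generation less than $d$ \emph{inner}. Fix a class-preserving injection of $V(T)$
into $[n]$, and condition on all copies of $T$ being present. We claim that the
probability that no further copy contains an inner edge tends to $e^{-\kappa N}$,
where $N$ is the number of inner edges.

The expected number of further copies meeting $V(T)$ in at least three vertices
is $o(1)$ by~\eqref{eq:overlap}. Note here that an $r$-subset of $V(T)$ which is
not a copy of $T$ needs both a new edge and a new hyperedge of $\cR$. The
expected number of further copies meeting $V(T)$ in just an inner edge tends to
$\kappa N$. If two of these share a new edge, the second has at least three
vertices in the union of $V(T)$ and the first. The same estimate shows that the
expected number of such pairs is $o(1)$. The claim follows from the inequalities
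of Harris and Janson.

Each copy of $T$ contributes a factor
$(1+o(1))\,pq^{k-1}n^{r-2}x_{l_3}\cdots x_{l_r}$ to the expected number of
injections with all copies present, where $l_3,\dots,l_r$ are the classes of its
new vertices. Divide by the number of orderings of the children of each edge and
of the new vertices of each copy. We find that the probability of seeing $T$,
embedded injectively, tends to its probability in $\TT$. These limits sum to
one, which proves the lemma.
\end{proof}

\subsection{The core}

Fix $0<\rho\le1/8$ and put $\theta:=\rho\lambda$. In any system we define
decreasing sets $\Sigma_0\supseteq\Sigma_1\supseteq\cdots$ of pairs $(e,K)$,
where $e$ is an edge of the copy $K$. The set $\Sigma_0$ contains all pairs. A
special copy $K$ is \emph{$j$-bad} if $(e,K)\notin\Sigma_j$ for one of its
crossing edges $e$. We put $(e,K)$ into $\Sigma_{j+1}$ in the following two
cases.
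\begin{enumerate}[label=(\roman*)]
\item The edge $e$ is crossing, and every copy $K'\ne K$ containing $e$ has an
internal edge $e'$ with $(e',K')\in\Sigma_j$.
\item The edge $e$ is internal and lies in at least $\lambda/2$ special copies
other than $K$, of which at most $\theta$ are $j$-bad.
\end{enumerate}

\begin{definition}[core, free]
The \emph{$j$-core} consists of the internal edges lying in at least $\lambda/2$
special copies, of which at most $\theta+1$ are $j$-bad. A crossing edge is
\emph{$j$-free} if every copy containing it has an edge in the $j$-core.
\end{definition}

If $e$ is internal and $(e,K)\in\Sigma_{j+1}$, then $e$ is in the $j$-core.
Together with (i) this gives
\begin{equation}\label{eq:free}
\begin{minipage}{0.85\textwidth}
if a special copy has its internal edge in the $j$-core and is not $(j+2)$-bad,
then all its crossing edges are $j$-free.
\end{minipage}
\end{equation}
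Let $\cK_j$ be obtained from $\cK$ by deleting the $j$-core. Let $R_j$ be the
number of special copies in $\cK$ which are $(j+2)$-bad but not $j$-bad.

\begin{lemma}\label{lem:value}
Let $c$ be sufficiently large in terms of $r$ and $\rho$, and let $\Pi$ and $x$ be
as in Lemma~\ref{lem:limit}. Then
\[
 \lim_{j\to\infty}\limsup_{n\to\infty}
 \Big(\Big|\frac{\Exp\,\alpha(\cK_j)}M-F(x)\Big|+\frac{\Exp R_j}M\Big)=0\,.
\]
\end{lemma}

\begin{proof}
We first work in $\TT$. The sets $\Sigma_j$ and the $j$-cores decrease with $j$,
so they stabilise on every finite part of $\TT$. Call their limits $\Sigma$ and
the \emph{core}, and call a special copy \emph{bad} if it is $j$-bad for some $j$.
Then (i), (ii) and the definition of the core remain valid with the indices
omitted. The assertion about $R_j$ follows from Lemma~\ref{lem:limit} and
dominated convergence. Let $\TT'$ be obtained from $\TT$ by deleting the core.

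\begin{claim}\label{cl:finite}
Almost surely, the root is in the core or its component in $\TT'$ is finite.
\end{claim}

\begin{proof}
An internal edge in class $i$ gives birth to a Poisson number of special copies,
with mean $c\prod_{l\ne i}x_l\in[0.9\lambda,1.1\lambda]$. Put
\[
 \beta:=\Prob\big(\Po(0.9\lambda)<\lambda/2\big)+\Prob\big(\Po(1)>\theta-1\big)\,.
\]
This is exponentially small in $c$, so we may assume that
$1.1\lambda k\kappa\beta\le1$ and $k\kappa\sqrt\beta<1$.

Let $K$ be the copy in which an edge $e$ was born. Whether $(e,K)\in\Sigma_j$
depends only on the classes of the ends of $e$ and on its descendants. Given
these classes, we claim that $\Prob\big((e,K)\notin\Sigma_j\big)$ is at most
$\beta$ if $e$ is internal, and at most $\kappa\beta$ if $e$ is crossing. This is
trivial for $j=0$. Suppose it holds for $j$. Every copy born to a crossing edge
has a new internal edge, so (i) fails with probability at most $\kappa\beta$. The
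number of $j$-bad copies born to an internal edge is Poisson with mean at most
$1.1\lambda k\kappa\beta\le1$, so (ii) fails with probability at most $\beta$.
This completes the induction. It also shows that the number of bad copies born to
an internal edge is Poisson with mean at most $1$.

Consider a chain of copies $K_1,\dots,K_\ell$, where $K_1$ is born to the root
and $K_{t+1}$ is born to a new edge of $K_t$. The expected number of chains is at
most $(k\kappa)^\ell$. By Mecke's formula, given a chain, its edges give birth to
further copies and their descendants independently and with the usual
distribution. Every edge lies in at most two copies of the chain, so the chain
contains at least $\ell/2$ internal edges. If one of these is not in the core,
then among the further copies born to it there are fewer than $\lambda/2$ special
ones or more than $\theta-1$ bad ones. Given the classes of the vertices of the
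chain, these events are independent and have probability at most $\beta$ each. So
the expected number of chains lying in $\TT'$ is at most
$(k\kappa\sqrt\beta)^\ell$, which tends to zero.
\end{proof}

By (i), (ii) and induction on $\ell$, we have $g^\ell(e,K)=g^0(e,K)$ for all
$(e,K)\in\Sigma$ and all $\ell$. So special copies that are not bad always warn
their internal edge. A core edge lies in at least $\lambda/2-\theta-1\ge2$ of
these. Hence it always has weight $0$ and sends only zero messages. Consequently
a copy containing a core edge never warns an edge of $\TT'$, and the messages in
$\TT'$ evolve as if the core were absent.

By Claim~\ref{cl:finite} and Lemma~\ref{lem:finite}, the weight of the root
therefore converges almost surely to a limit $w$. This is $0$ if the root is in
the core, and otherwise it is the limiting weight of the root within its
component of $\TT'$.

Messages directed towards the root from disjoint subtrees are independent, given
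the classes of the ends of the edges sending them. By induction, an edge between
classes $i$ and $i'$ is warned at time $\ell$ by a Poisson number of the copies
born to it, with mean $D_{ii'}(x,y^\ell)$. Letting $\ell\to\infty$ and using
Lemma~\ref{lem:cavity}, we obtain $\Exp w=F(x)$.

Now return to $\cK_j$. If $e$ lies in a component of $\cK_j$ which is a tree with
at most $L$ edges, let $\varphi(e)$ be its limiting weight within that component.
Otherwise let $\varphi(e)=0$. By Lemma~\ref{lem:finite},
$\alpha(\cK_j)-\sum_e\varphi(e)$ lies between zero and the number of edges in the
remaining components of $\cK_j$. Lemma~\ref{lem:limit} applies both to this
number and to $\sum_e\varphi(e)$. In $\TT$, almost surely, for all large $j$ and
$L$ the root is not in a remaining component and has $\varphi=w$. The lemma
follows by dominated convergence.
\end{proof}

\section{Expansion}\label{sec:exp}

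The statements in this section do not involve a partition.

\begin{lemma}\label{lem:exp}
For every $\eta>0$ there is $0<\delta<1/4$ such that, for all sufficiently large
$c$ and every $\gamma>0$, the following hold a.a.s.
\begin{enumerate}[label=(\alph*)]
\item For each vertex $v$ let $X_v$ and $Y_v$ be any sets of edges at $v$, with
$|X_v|\le\delta m$. Then the number of pairs $(v,K)$, where $K$ is a copy
containing an edge of $X_v$ and a different edge of $Y_v$, is at most
\[\eta c\sum_v\big(|X_v|+|Y_v|\big)+\gamma M\,.\]
\item Let $X\subseteq G$ have maximum degree at most $\delta m$, and let
$Y\subseteq G$ have at most $\delta M$ edges. Then at most
$\eta c\,(|X|+|Y|)+\gamma M$ copies contain an edge of $X$ and an edge of $Y$
that are vertex-disjoint.
\item For every vertex $v$ and all disjoint sets $N_1,\dots,N_s$ of neighbours of
$v$, each of size at least $\delta m$, at least $\delta^scm/3$ copies consist of
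$v$ and one vertex from each $N_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
Parts (a) and (b) remain true when $\delta$ is decreased, and we shall prove (c)
for every fixed $\delta$. We may therefore treat the parts separately. For (a)
and (c), fix $v$ and condition on its neighbourhood $N(v)$, of size at most $2m$.
An $s$-subset of $N(v)$ forms a copy with $v$ with probability
$\pi:=pq^{\binom s2}$, and $\pi m^{r-2}\to c$. Subsets that pairwise share at most
one vertex do so independently.

\smallskip\noindent{\sl Proof of (a).}
Identify edges at $v$ with their other ends. Let $z$ be an integer with
$\gamma m\le z\le3m$, and let $X,Y\subseteq N(v)$ satisfy $|X|\le\delta m$ and
$|X|+|Y|\le z$. The expected number of copies containing $v$ and distinct
vertices of $X$ and $Y$ is at most
\[
 \mu:=2^rcz\min(\delta,z/m)\le2^rcz\sqrt{\delta z/m}\,.
\]
Put $t:=\lceil\eta cz\rceil$. The probability that at least $t$ of these copies
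are not overlapping is at most $\mu^t/t!\le(e\mu/t)^t$. If $\delta$ is small in
terms of $\eta$, then $e\mu/t\le\sqrt{z/(8em)}$. If also $\eta c\ge2$, the
probability is at most $(z/(8em))^z$. There are at most $(4em/z)^z$ choices of
$(X,Y)$. So, summing over $z$ and $v$, the probability of any failure is at most
$n2^{1-\gamma m}=o(1)$.

We apply this at each $v$ with $z=\max(|X_v|+|Y_v|,\lceil\gamma m\rceil)$, and sum
over $v$. The overlapping copies contribute $o(M)$ by~\eqref{eq:second}. This
gives (a) with $\gamma$ replaced by a constant multiple of itself, which suffices
because $\gamma$ is arbitrarily small.

\smallskip\noindent{\sl Proof of (c).}
We may assume $|N_i|=\lceil\delta m\rceil$. The expected number of the copies in
question is $\mu=(1+o(1))\delta^scm$. By~\eqref{eq:overlap}, the expected number
of pairs of them sharing at least three vertices is $o(m)$. Janson's inequality
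bounds the probability that there are fewer than $\mu/2$ by $e^{-\mu/9}$. There
are at most $nr^{2m}$ choices of $v$ and the $N_i$, so a union bound proves (c)
for large $c$.

\smallskip\noindent{\sl Proof of (b).}
We may assume $r\ge4$ and $\gamma\le\delta$. As in (a), it suffices to show that
a.a.s.\ there are at most $\eta cz$ copies in question whenever $z$ is an integer
with $|X|+|Y|\le z$ and $\gamma M\le z\le3\delta M$. The plan is to use (a) to
show that the edges of these copies adjacent to $X$ are seldom shared. This
supplies enough independence for a union bound.

Put $W:=n^{r-4}q^{\binom{r-2}2-1}$. We first note that a.a.s.
\begin{equation}\label{eq:W}
\begin{minipage}{0.85\textwidth}
for all $z\ge\gamma M$, any set of at most $z$ edges meets at most $3Wz$ cliques
of order $r-2$ in $G$.
\end{minipage}
\end{equation}
For $r=4$ this is trivial. For $r\ge5$, the number $W_f$ of such cliques
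containing a given edge $f$ has mean at most $W$ and variance
$O\big(\sum_{j=3}^{r-2}W^2/\sigma_j\big)=o(W^2)$. Hence
$\Exp\sum_{f\in G}\max(W_f-2W,0)=o(WM)$, and~\eqref{eq:W} follows.

Let $\eta':=2^{-r}\eta/(24r)$ and $\eta'':=\eta'/(2r)$. Take $\delta$ small enough
that (a) holds for $\eta''$, and use it with $\gamma':=\eta c\gamma/8$ in place of
$\gamma$. Suppose that $X$, $Y$ and $z$ violate our assertion. For each of the
more than $\eta cz$ copies $K$ fix vertex-disjoint edges $e_K\in X$ and $f_K\in Y$
of $K$.

Let $X_v$ be the set of edges of $X$ at $v$. Let $Z_v$ be the set of edges $g$ at
$v$ that lie in more than $\eta'c$ copies containing an edge of
$X_v\setminus\{g\}$. Let $N$ count the pairs $(v,K)$ where $K$ contains an edge of
$X_v$ and a different edge of $Z_v$. Then $\eta'c\sum_v|Z_v|\le rN$, so (a) gives
\[
 N\le\eta''c\Big(2z+\sum_v|Z_v|\Big)+\gamma'M\le2\eta''cz+\tfrac12N+\gamma'M\,.
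\]
Thus $N\le\eta cz/2$. We discard every copy occurring in one of these pairs. For
a uniformly random $U\subseteq[n]$ we have $U\cap V(K)=e_K$ with probability
$2^{-r}$. So there is a set $U$ for which at least $T:=2^{-r-1}\eta cz$ of the
remaining copies satisfy this.

Each of these copies has $2(r-2)$ edges between $U$ and its complement
$\overline U$. Each such edge lies in at most $\eta'c$ of them, by the definition
of $Z_v$. Since $3z\cdot2r\eta'c=T/2$, a greedy choice yields
\begin{equation}\label{eq:tuples}
\begin{minipage}{0.85\textwidth}
at least $(T/2)^{3z}$ sequences of $3z$ of these copies in which no two share an
edge between $U$ and $\overline U$.
\end{minipage}
\end{equation}

It remains to show that this is unlikely. Fix $U$ and $z$, and condition on $G[U]$
and $G[\overline U]$. We may assume that these have at most $2M$ edges in total.
We may also assume that $X\subseteq G[U]$ and $Y\subseteq G[\overline U]$, and,
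by~\eqref{eq:W}, that $Y$ meets at most $3Wz$ cliques of order $r-2$ in
$G[\overline U]$. There are at most $(2eM/z)^z$ such pairs $(X,Y)$. Fix one.

Every copy in~\eqref{eq:tuples} is the union of an edge of $X$ and one of these
cliques, which leaves at most $3Wz^2$ candidates. A candidate is a copy with
probability $pq^{2(r-2)}$, and candidates sharing no pair between $U$ and
$\overline U$ are independent. So the expected number of sequences
in~\eqref{eq:tuples} is at most $\mu^{3z}$, where
\[
 \mu:=3Wz^2pq^{2(r-2)}=3z^2pq^{k-2}n^{r-4}\le2cz^2/M\,.
\]
By Markov's inequality,~\eqref{eq:tuples} holds for some $(X,Y)$ with probability
at most
\[
 \Big(\frac{2eM}z\Big)^{z}\Big(\frac{2\mu}T\Big)^{3z}
 \le\Big(\frac{2eM}z\Big)^{z}\Big(\frac{2^{r+3}z}{\eta M}\Big)^{3z}\le2^{-z}\,,
\]
provided $\delta$ is small in terms of $\eta$. Summing over $z\ge\gamma M$ and the
$2^n$ sets $U$ gives $o(1)$.
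\end{proof}

\section{Largest undetected subgraphs}\label{sec:proof}

We need the sparse versions of the stability theorem and the removal lemma.

\begin{theorem}[Conlon \& Gowers~\cite{CG}; see also~\cite{Sam,CGSS}]\label{thm:stab}
For all $r\ge3$ and $\delta>0$ there are $C,\zeta>0$ such that if
$q\ge Cn^{-2/(r+1)}$, then the following hold a.a.s.
\begin{enumerate}[label=(\alph*)]
\item Every $K_r$-free subgraph of $G(n,q)$ with at least $(1-1/s-\zeta)M$ edges
can be made $s$-partite by deleting at most $\delta M$ edges.
\item Every subgraph of $G(n,q)$ with at most $\zeta q^kn^r$ cliques of order $r$
can be made $K_r$-free by deleting at most $\delta M$ edges.
\end{enumerate}
\end{theorem}

We also use the following form of the bounded differences inequality
(see~\cite{McD}). Let $Z$ be a function of independent $\{0,1\}$-valued variables
whose means sum to at most $\mu$. If changing one variable changes $Z$ by at most
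$L$, then
\begin{equation}\label{eq:bd}
 \Prob\big(|Z-\Exp Z|\ge t\big)\le2\exp\Big(-\frac{t^2}{2L^2\mu+Lt}\Big)\,.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We choose constants in the following order. Let $\delta_1$ be given by
Lemma~\ref{lem:exp} for $\eta_1:=s^{2-r}/100$, so that $\eta_1c=\lambda/100$. Put
$\xi:=\delta_1^s/3$ and $\rho:=\xi/8$. Let $\delta_2$ be given by
Lemma~\ref{lem:exp} for $\eta_2:=\xi/100$, and put
$\delta:=\min(\delta_1\delta_2/4,\delta_0^2/2)$. Finally, let $c$ be large in terms
of all of these. They depend only on $r$.

Call a partition $\Pi$ \emph{nearly balanced} if its vector of class proportions
is nearly uniform. Call a graph $S$ \emph{admissible for $\Pi$} if it has at most
$\delta M$ internal edges, and every vertex has at most as many $S$-neighbours in
its own class as in each other class. Let $\alpha_\Pi$ be the largest size of an
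undetected subgraph of $G$ which is admissible for $\Pi$.

\begin{claim}\label{cl:stab}
A.a.s.\ $\ex(G,\cR)=\max_\Pi\alpha_\Pi$, the maximum being over nearly balanced
partitions.
\end{claim}

\begin{proof}
We use a union bound over subgraphs, as in~\cite{ABHP}. Given $\zeta>0$, a fixed
subgraph of $G$ with more than $\zeta q^kn^r$ cliques of order $r$ is undetected
with probability at most $\exp(-\zeta pq^kn^r)\le e^{-\zeta cM}$. A.a.s.\ $G$ has at
most $2^{2M}$ subgraphs. So, for large $c$, a.a.s.\ no such subgraph is undetected.

A largest undetected subgraph $S$ has at least $(1-1/s)e(G)$ edges. As $c$ is
large, we can apply parts (b) and (a) of Theorem~\ref{thm:stab} in turn, with
sufficiently small parameters. They show that $S$ can be made $s$-partite by
deleting at most $\delta M$ edges.

Let $\Pi$ maximise the number of crossing edges of $S$. Then $S$ is admissible for
$\Pi$. If $x$ is the vector of class proportions, then by~\eqref{eq:mixing} the
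graph $G$ has $\big(1-\frac1s-\sum_l(x_l-\frac1s)^2+o(1)\big)M$ crossing edges. This
is at least $|S|-\delta M$, so $\sum_l(x_l-\frac1s)^2\le\delta+o(1)$. Hence $\Pi$ is
nearly balanced.
\end{proof}

\begin{claim}\label{cl:conc}
For every $\gamma>0$, a.a.s.\ $|\alpha_\Pi-\Exp\alpha_\Pi|\le2\gamma M$ for all
$\Pi$, and $|\ex(G,\cR)-\Exp\ex(G,\cR)|\le2\gamma M$.
\end{claim}

\begin{proof}
If we delete an edge from an admissible graph, then admissibility can be restored
by deleting at most one internal edge at each of its ends. So changing one edge of
$G$ or one hyperedge of $\cR$ changes $\alpha_\Pi$ by at most $3$.

By Markov's inequality, a.a.s.\ $G$ has at most $(M\log n)/p$ cliques of order $r$.
Given such a graph $G$, only these $r$-sets matter for $\cR$. So~\eqref{eq:bd}
shows that $|\alpha_\Pi-\Exp(\alpha_\Pi\mid G)|\le\gamma M$, except with probability
$e^{-\Omega(M/\log n)}$. A second application of~\eqref{eq:bd}, to the edges of $G$,
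gives $|\Exp(\alpha_\Pi\mid G)-\Exp\alpha_\Pi|\le\gamma M$, except with probability
$e^{-\Omega(M)}$. Since $M=\Omega(n^{3/2})$, we can sum over all $s^n$ partitions.
The same argument applies to $\ex(G,\cR)$.
\end{proof}

The central step is that using the core brings no advantage.

\begin{claim}\label{cl:exchange}
For every $\gamma>0$, a.a.s.\ we have $\alpha_\Pi\le\alpha(\cK_j)+3R_j+3\gamma M$ for
all $\Pi$ and $j$.
\end{claim}

\begin{proof}
Assume the conclusions of Lemma~\ref{lem:exp} for $\eta_1$ and $\eta_2$. Let $S$ be
undetected and admissible for $\Pi$. Let $I$ be the set of edges of $S$ in the
$j$-core, and let $D$ be the set of $j$-free crossing edges of $G$ outside $S$.

The graph $(S\setminus I)\cup D$ avoids the $j$-core. A copy inside it cannot use an
edge of $D$, by the definition of $j$-free, and it cannot lie in $S$. Hence
$|S|-|I|+|D|\le\alpha(\cK_j)$, and it suffices to prove
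\begin{equation}\label{eq:goal}
 |I|\le|D|+3R_j+3\gamma M\,.
\end{equation}
We may assume $|D|\le|I|\le\delta M$. Call a special copy \emph{blocking} if its
internal edge is in $I$ and it is not $j$-bad. By~\eqref{eq:free}, all but at most
$R_j$ blocking copies have only $j$-free crossing edges. As $S$ is undetected, each
of those contains an edge of $D$.

We first deal with the set $B$ of vertices whose degree in $I$ exceeds $\delta_1m$.
We have $|B|\le\delta n/\delta_1\le\delta_2n/4$. By admissibility, each $v\in B$ has
more than $\delta_1m$ neighbours in $S$ in every other class. By
Lemma~\ref{lem:exp}(c), at least $\xi cm$ special copies have an internal edge from
$I$ at $v$ and have all their edges at $v$ in $S$. At most
$2m(\theta+1)\le\xi cm/2$ of these are $j$-bad. So there are at least
$\xi cm|B|/2-2R_j$ pairs $(v,K)$ such that $v\in B$ is an end of the internal edge of
the special copy $K$, and $K$ contains an edge of $D$ not incident to $v$.

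For each such pair choose an end $u$ of this edge of $D$. Then $K$ contains two
distinct edges at $u$, one leading to $B$ and one in $D$. Each pair $(u,K)$ arises
at most twice. By~\eqref{eq:mixing}, only $o(n)$ vertices $u$ have more than
$\delta_2m$ neighbours in $B$. By~\eqref{eq:second} and the Cauchy--Schwarz
inequality, a.a.s.\ only $o(M)$ copies meet these vertices. For every other $u$ let
$X_u$ be the set of edges from $u$ to $B$, and let $Y_u$ be the set of edges of $D$
at $u$. Lemma~\ref{lem:exp}(a) gives
\[
 \tfrac12\xi cm|B|-2R_j\le2\eta_2c\,\big(2m|B|+2|D|\big)+3\gamma M\,.
\]
As $\eta_2=\xi/100$ and $c$ is large, we obtain $m|B|\le|D|/10+R_j+\gamma M$. Thus at
most $|D|/5+2R_j+2\gamma M$ edges of $I$ meet $B$.

The set $I'$ of the remaining edges of $I$ has maximum degree at most $\delta_1m$.
Each of its edges lies in at least $\lambda/2-\theta-1\ge\lambda/3$ blocking copies.
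In such a copy an edge of $D$ is either adjacent to the internal edge or
vertex-disjoint from it. Parts (a) and (b) of Lemma~\ref{lem:exp} bound these two
cases, and give
\[
 \tfrac13\lambda|I'|-R_j\le3\eta_1c\,\big(|I'|+|D|\big)+2\gamma M\,.
\]
As $\eta_1c=\lambda/100$, we obtain $|I'|\le|D|/10+R_j+\gamma M$. Adding the two
bounds proves~\eqref{eq:goal}.
\end{proof}

We can now conclude. For each $n$ let $\Pi$ be a nearly balanced partition that
maximises $\Exp\alpha_\Pi$. Consider any subsequence along which its class
proportions converge, say to $x$. Take expectations in Claim~\ref{cl:exchange}; the
exceptional event contributes $o(M)$, because $\alpha_\Pi\le e(G)$. Letting first
$n\to\infty$, and then $j\to\infty$ and $\gamma\to0$, Lemmas~\ref{lem:value}
and~\ref{lem:cavity} give
\[
 \limsup_{n\to\infty}\frac{\Exp\alpha_\Pi}M\le F(x)\le f_r(c)\,.
\]
By Claims~\ref{cl:stab} and~\ref{cl:conc}, a.a.s.\ $\ex(G,\cR)\le(f_r(c)+o(1))M$.

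For the lower bound let $\Pi$ be an equipartition. Since
$\ex(G,\cR)\ge\alpha(\cK_j)$ for all $j$, Lemmas~\ref{lem:value}
and~\ref{lem:cavity} give $\Exp\ex(G,\cR)\ge(f_r(c)-o(1))M$. The theorem follows from
Claim~\ref{cl:conc} and $e(G)=(1+o(1))M$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:threshold}]
Choose $\eps_0$ so that $c_\eps\ge2c_0$ for $\eps<\eps_0$. We may assume
$\gamma\le1/2$. For the $1$-statement, decrease $p$ to $(1+\gamma)c_\eps\vartheta_q(n)$,
and apply Theorem~\ref{thm:main} and Proposition~\ref{prop:f}.

For the $0$-statement, note that $\Exp\ex(G,\cR)/M$ is non-increasing in $p$. It is
also non-increasing in $q$, as one sees by keeping each edge independently with a
fixed probability. Increase $p$, and if necessary then $q$, until
$p/\vartheta_q(n)=(1-\gamma)c_\eps$. Theorem~\ref{thm:main} then shows that for the
original parameters
\[
 \Exp\ex(G,\cR)\ge\big(f_r((1-\gamma)c_\eps)-o(1)\big)M\,.
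\]
By the Efron--Stein inequality, the variance of $\ex(G,\cR)$ is at most
$q\binom n2+pq^k\binom nr=O(M)$. Since $M\to\infty$ and $f_r$ is strictly decreasing,
Chebyshev's inequality completes the proof.
\end{proof}

\section{The rest of the window}\label{sec:conc}

Our results leave part of the critical window untouched, and we have not computed
$c_0$. We close with three problems.

\smallskip\noindent{\bf Intermediate densities.}
Does $\ex(G,\cR)/e(G)$ converge for every $c$? For intermediate $c$ we expect that
the optimum is not determined locally, as for independent sets in sparse random
graphs of large average degree. Formula~\eqref{eq:f} should then fail. The usual
interpolation proofs of convergence need a convexity property which clique densities
lack. Ho~\cite{Ho} has recently removed the corresponding assumption for Gaussian
spin glasses.

\smallskip\noindent{\bf Exactly Tur\'annical hypergraphs.}
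It is shown in~\cite{ABHP} that the property of detecting every graph with more edges
than the Tur\'an graph has a sharp threshold $c_nn^{3-r}$. The authors suggest that
$c_n$ converges, and prove this for $r=3$. Corollary~\ref{cor:threshold} is the
analogous statement for the approximate property with small $\eps$. It does not
settle their question for $r\ge4$.

\smallskip\noindent{\bf Growing $c$.}
Suppose that $p=1$ and $\lambda\to\infty$, with $\lambda\le(1-\gamma)\log M$ for some
fixed $\gamma>0$. Proposition~\ref{prop:f} suggests that $\ex(G,K_r)$ exceeds the
size of a largest $(r-1)$-partite subgraph by $(1+o(1))e^{-\lambda}M/(r-1)$. A proof
would connect Theorem~\ref{thm:intro} with the exact results of~\cite{DK,HS,HSZ}.

\end{document}
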